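\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,enumitem,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\pos}{\mathrm{pos}}
\DeclareMathOperator{\Div}{div}
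\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title[Hamiltonian fluid with conservative noise]{Hamiltonian fluid with conservative noise: finite transport coefficients and the Navier--Stokes time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Newtonian particles in dimension $d\ge3$ which interact through a repulsive pair potential and undergo random collisions that conserve momentum and energy. At fixed density, in the low-activity or high-temperature regime, we prove that the Green--Kubo shear viscosity, bulk viscosity and heat conductivity are bounded above and away from zero. The bounds are uniform in the size $L$ of the system and in the observation time $t\le L^2$. We also show that the sound, shear and heat modes of wave vector $k$ follow the linearised Euler equations up to times of order $|k|^{-2}$, and no longer. The main step is a sharp Boltzmann--Gibbs inequality for functions of the positions, on which the noise does not act.
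\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The formulas of Green and Kubo \cite{Green,Kubo} express the viscosities and the heat conductivity of a fluid through the equilibrium fluctuations of its microscopic currents. The Navier--Stokes equations can describe a particle system only if these expressions are finite. This is a delicate matter, because conservation of momentum is expected to make current correlations decay only like $t^{-d/2}$ \cite{AW,EHL}. The coefficients should therefore be finite precisely when $d\ge3$. For Hamiltonian fluids at fixed density this is a long-standing open problem, and finiteness enters derivations of the Navier--Stokes corrections as an assumption \cite{Spohn,EM}.

Olla, Varadhan and Yau \cite{OVY} supplied the ergodicity needed for hydrodynamics by adding a noise which exchanges the momenta of nearby particles and respects the conservation laws. With this noise, and a kinetic energy that keeps velocities bounded, they derived the Euler equations (see also \cite{LO}). To our knowledge, the finiteness of the transport coefficients has remained open for such fluids as well. Our first aim is to prove it.

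Our second aim is to determine the time scale on which dissipation sets in. According to the Navier--Stokes equations, a hydrodynamic mode of wave vector $k$ is damped at a rate of order $|k|^2$. We prove upper and lower bounds of this order for all $d+2$ modes of the particle system.

\subsection{The particle system}

Let $d\ge3$ and $\Lambda\coloneqq\R^d/L\Z^d$. The particles have positions $q_i\in\Lambda$ and momenta $p_i\in\R^d$, and $q_{ij}$ is the shortest vector representing $q_i-q_j$. The Hamiltonian and its Liouville operator are
\[
 H\coloneqq\sum_i\frac{|p_i|^2}2+\sum_{i<j}V(q_{ij}),\qquad
 A\coloneqq\sum_i\bigl(p_i\cdot\nabla_{q_i}-\nabla_{q_i}H\cdot\nabla_{p_i}\bigr).
\]
In addition, each pair $\{i,j\}$ collides at rate $\gamma\psi_{ij}$, where $\psi_{ij}\coloneqq\psi(q_{ij})$ and $0<\gamma\le1$. A collision replaces the two momenta by
\[
 \frac{p_i+p_j}2\pm\frac{|p_i-p_j|}2\,n,\qquad n\text{ uniform on }\mathbb S^{d-1}.
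\]
Let $\Pi_{ij}$ denote the average over the outcomes of this collision. The generator is
\begin{equation}\label{eq:gen}
 A+\gamma S,\qquad S\coloneqq\sum_{i<j}\psi_{ij}\,(\Pi_{ij}-1).
\end{equation}
The process starts from the grand-canonical Gibbs measure $\mu$ at unit temperature. Under $\mu$, the momenta are independent standard Gaussians, and the particle number $N$ and the positions have weight $\frac{z^N}{N!}\exp(-\sum_{i<j}V(q_{ij}))$. In $L^2(\mu)$ the operator $A$ is skew-adjoint and each $\Pi_{ij}$ is an orthogonal projection. Hence the process is stationary, and its time reversal has generator $-A+\gamma S$.

The following assumptions are in force throughout.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The potential $V$ is smooth, radial, non-negative and supported in the unit ball, and $z>0$ satisfies
\[
 zC_V<1,\qquad C_V\coloneqq\int_{\R^d}(1-e^{-V})\,dx.
\]
\item\label{A2} The rate $\psi$ is continuous and radial, and $c\,e^{-C|x|^\nu}\le\psi(x)\le Ce^{-c|x|}$ for some $c,C>0$ and $\nu<d$.
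\end{enumerate}
Temperature $T$ is obtained by replacing $V$ with $V/T$. Thus \ref{A1} holds at any temperature if the density is small, and at any density if the temperature is high. Assumption \ref{A2} allows exponential and Gaussian rates of any amplitude.

\subsection{Outline of results}

Let $\cJ(t)$ be a component of the total momentum or energy current, integrated over $[0,t]$, with its projection on the conserved quantities removed. The corresponding Green--Kubo coefficient, in the form of Helfand \cite{Helfand}, is $\E|\cJ(t)|^2/(2t|\Lambda|)$. Our first main result, Theorem~\ref{thm:GK}, states that
\begin{equation}\label{eq:introGK}
 c\,\gamma\ \le\ \frac{\E|\cJ(t)|^2}{2t|\Lambda|}\ \le\ \frac C\gamma\qquad\text{for all large $L$ and all }0<t\le L^2 .
\end{equation}
In particular, these bounds survive when first $L\to\infty$ and then $t\to\infty$. We do not prove that the latter limit exists.

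The second main result, Theorem~\ref{thm:modes}, concerns a normalised sound, shear or heat mode $\zeta$ with small wave vector $k$ and frequency $\omega$. It states that
\begin{equation}\label{eq:intromodes}
 c\,\gamma|k|^2t\ \le\ \E\bigl|\zeta(t)-e^{-\ii\omega t}\zeta(0)\bigr|^2\ \le\ \frac C\gamma|k|^2t\qquad\text{for }0<t\le c\gamma|k|^{-2}.
\end{equation}

The difficulty lies in the virial part of the stress. It depends on the positions alone, so $S$ annihilates it, and its $H^{-1}$ norm for the noise is infinite. We show that it can be written as $Af+r$, where $f$ is linear in the momenta and $r$ is controlled by the noise. Section~\ref{sec:static} collects the equilibrium estimates needed for this, and Section~\ref{sec:diss} identifies functions which the noise controls. In Section~\ref{sec:BG} we construct $f$ and deduce the Boltzmann--Gibbs inequality. Section~\ref{sec:transport} contains the proofs of \eqref{eq:introGK} and \eqref{eq:intromodes}.

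\subsubsection*{\textbf{Novelty.}}
Finite viscosity in $d\ge3$ is known for stochastic lattice gases \cite{EMY,BEM}, through the fluctuation--dissipation decomposition also used for asymmetric exclusion \cite{LY}. There the limit exists too, but the equilibrium is a product measure and the symmetric part of the generator moves the particles. For hard spheres, fluctuating hydrodynamics has been derived in a limit of vanishing density \cite{BGSS}.

The closest results on Hamiltonian systems with momentum-conserving noise concern lattices of oscillators. Basile, Bernardin and Olla \cite{BBO} bound the heat conductivity of convex anharmonic crystals in $d\ge3$. The heat current of a crystal is linear in the momenta, so the noise acts on it directly. Olla and Xu \cite{OX} derive the linearised Euler equations for an anharmonic chain, in some cases beyond the Euler time scale. They need a noise which also moves the positions, and they leave open the case of a noise acting only on the velocities. Estimate \eqref{eq:intromodes} answers the counterpart of that question for fluids in $d\ge3$, on the optimal time scale.

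Several of our tools are standard. The passage from a decomposition $Af+r$ to a variance bound is the resolvent method of \cite{KLO}. Test functions which are linear in the momenta and solve a divergence equation are familiar from hypocoercivity \cite{DMS,CLW}. Moment bounds are obtained from a Poincar\'e inequality as in stochastic homogenisation \cite{GO}. What is new is a solution of the divergence equation on configuration space whose remainder is controlled by the collisions uniformly in the volume.

\subsection{Summary of the notation}

\begin{center}
\begin{tabular}{lll}
\toprule
$q^i$, $q+x$ & Configuration $q$ with $q_i$ removed, with $x$ added & \\
$\jp x$ & $1+|x|$, where $|x|$ is the distance to $0$ in $\Lambda$ & \\
$\ee(x)$, $\ee_i$, $\ee_{ij}$ & $e^{-\ii k\cdot x}$, $\ee(q_i)$, $(\ee_i+\ee_j)/2$ & \\
$\eps$ & $(|k|^2+L^{-2})^{1/2}$ & \\
$I=(I^1,\dots,I^{d+1})$ & Collision invariants $\bigl(p,(|p|^2-d)/2\bigr)$ & \\
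$U$, $D_x$, $\delta$ & Local energy, difference operator and its adjoint & Sec.~\ref{sec:calculus}\\
$X\prec w$ & Bound on all moments & Def.~\ref{def:prec}\\
$\Phi_k$, $\hat\Phi_k$ & Mode of an observable, and its projected version & Sec.~\ref{sec:obs}\\
$Q^\alpha_k$, $J^\alpha_k$ & Conserved fields and their Hamiltonian currents & \eqref{eq:Q}, \eqref{eq:J}\\
$\cD$ & Dirichlet form of $S$ & \eqref{eq:D}\\
$K=K_1+K_2$ & Gradient of the Green function of $\Lambda$ & \eqref{eq:K}\\
\bottomrule
\end{tabular}
\end{center}

\medskip
Wave vectors satisfy $k\in(2\pi/L)\Z^d$ and $|k|\le1$, and $L\ge L_0$ with $L_0$ large. The constants $c$, $C$ and $L_0$ may depend on $d$, $V$, $z$, $\psi$ and the observable considered, but never on $L$, $k$, $\gamma$, $t$ or $\omega$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product of complex random variables, and $\|\cdot\|_2$, $\|\cdot\|_\infty$ for norms of functions on $\Lambda$. A polynomial in the momenta is \emph{centred} if its Gaussian mean is zero.

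\section{Equilibrium estimates and observables}\label{sec:static}

This section involves only the Gibbs measure. We first set up a calculus for moment bounds and then introduce the observables.

\subsection{Calculus for the Gibbs measure}\label{sec:calculus}

A \emph{field} is a function $b(x,q)$ of a point and a configuration. Set
\[
 U(x,q)\coloneqq\sum_jV(x-q_j),\qquad D_xF(q)\coloneqq F(q+x)-F(q),
\]
\[
 \delta(b)\coloneqq\sum_ib(q_i,q^i)-z\int_\Lambda(e^{-U}b)(x,q)\,dx .
\]
The definition of $\mu$ gives the Georgii--Nguyen--Zessin identity and the associated integration by parts,
\begin{equation}\label{eq:GNZ}
 \E\sum_ib(q_i,q^i)=z\int_\Lambda\E[e^{-U}b]\,dx,\qquad
 \E[\delta(b)F]=z\int_\Lambda\E[e^{-U}b\,D_xF]\,dx .
\end{equation}
Since $U\ge0$, the positions are stochastically dominated by a Poisson process of intensity $z$ \cite{GK}. The number of particles in a unit ball therefore has all exponential moments, uniformly in $L$. Moreover $\E e^{-U}\ge e^{-zC_V}$, so that $c|\Lambda|\le\E N\le C|\Lambda|$.

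Given the configuration outside a cube of side $3$, that cube is empty with probability at most $1/(1+z)$. Indeed, a particle in its central unit cube does not interact with the outside. Packing disjoint cubes into a ball, we obtain
\begin{equation}\label{eq:void}
 \mu\bigl(\text{no particle within distance $r$ of }x\bigr)\le Ce^{-cr^d}\qquad\text{for }r\le\operatorname{diam}\Lambda .
\end{equation}

\begin{defi}\label{def:prec}
Let $X$ be a random variable and $w\ge0$ a number, both depending on parameters such as $L$, $k$ or points of $\Lambda$. We write $X\prec w$ if $\|X\|_{L^n(\mu)}\le C_nw$ for every $n<\infty$, uniformly in the parameters. A field $b$ is \emph{quasi-local} if
\[
 b(x,q)\prec1\qquad\text{and}\qquad D_yb(x,q)\prec e^{-c|x-y|}.
\]
It is \emph{covariant} if translating both $x$ and $q$ by $y$ multiplies it by $\ee(y)$.
\end{defi}

By the inequalities of H\"older and Minkowski, bounds of the form $\prec$ can be multiplied and integrated. They can also be summed over particles:
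\begin{equation}\label{eq:sum}
 b(y,q)\prec w(y)\quad\Longrightarrow\quad\sum_i|b(q_i,q^i)|\prec\int_\Lambda\,\sup_{|y'-y|\le1}w(y')\,dy .
\end{equation}
To see this, split the sum into unit balls. If a ball contains $m$ particles, the sum over it satisfies $(\sum|b|)^n\le m^{n-1/2}(\sum|b|^{2n})^{1/2}$. Now apply the Cauchy--Schwarz inequality and \eqref{eq:GNZ}. We use these three rules without further comment.

The condition $zC_V<1$ enters only through the next result, which is proved in Appendix~\ref{sec:BD}.

\begin{prop}\label{prop:BD}
\begin{enumerate}[label=(\roman*)]
\item Every square-integrable $F(q)$ satisfies $\Var F\le C\int_\Lambda\E|D_yF|^2\,dy$.
\item Let $\Phi(q)=c_0N+\sum_{i\ne j}\ell(q_{ij})$, where $\ell$ is Lipschitz and supported in the unit ball. Then $\Phi-\E\Phi=\delta(v)$ for a translation-invariant field $v$. This field is Lipschitz in each particle position, and
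\begin{equation}\label{eq:v}
 |v(x,q)|\le C\varpi_x(q),\qquad|D_yv(x,q)|+|\nabla_yv(x,q+y)|\le Ce^{-\eta|x-y|}\varpi_x(q).
\end{equation}
Here $\varpi_x(q)\coloneqq M+\sum_je^{-\eta|x-q_j|}\prec1$, the constants $\eta,M>0$ are independent of $L$, and $C$ depends on $\Phi$ only through bounds on $|c_0|$ and the Lipschitz constant of $\ell$.
\end{enumerate}
\end{prop}

Call a function $w>0$ on $\Lambda$ \emph{tempered} if $w(x)\le C\jp{x-y}^{2d}w(y)$. In that case $\|w\|_\infty\le C\|w\|_2$.

\begin{lem}\label{lem:moments}
If $F(q)$ has finite moments and $D_yF\prec w(y)$, then $F-\E F\prec\|w\|_2+\|w\|_\infty$.

In particular, let $b$ be quasi-local, $w$ tempered, and $\chi$ a deterministic function with $|\chi|\le w$. Then $F-\E F\prec\|w\|_2$ both for $F=\sum_i\chi(q_i)b(q_i,q^i)$ and for $F=\int\chi(x)b(x,q)\,dx$.
\end{lem}
\begin{proof}
We may assume that $F$ is real, $\E F=0$ and $\|w\|_2+\|w\|_\infty=1$. Proposition~\ref{prop:BD}(i) gives $\E F^2\le C$. Apply it next to $F^m$, using $|D_yF^m|\le C_m(|F|^{m-1}|D_yF|+|D_yF|^m)$. By H\"older's inequality,
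\[
 \|F\|_{L^{2m}}^{2m}\le\|F\|_{L^m}^{2m}+C_m\bigl(\|F\|_{L^{2m}}^{2m-2}+1\bigr).
\]
Induction over $m=2,4,8,\dots$ proves the first claim. In both examples, quasi-locality and temperedness give $D_yF\prec w(y)$.
\end{proof}

\subsection{Observables and currents}\label{sec:obs}

\begin{defi}[Observable]
An \emph{observable} $\Phi$ is a family of functions
\begin{equation}\label{eq:obs}
 \Phi_k=\sum_i\ee_i\,h(p_i)+\sum_{m=1}^{m_0}\sum_{i\ne j}\ee_i\,\ell_m(q_{ij})\,P_m(p_i,p_j),
\end{equation}
where $h$ and $P_m$ are polynomials and $|\ell_m(x)|\le Ce^{-c|x|}$. If $P_m$ is not centred, we require $\ell_m$ to be smooth and supported in the unit ball.
\end{defi}

The conserved fields are the observables
\begin{equation}\label{eq:Q}
 Q^0_k\coloneqq\sum_i\ee_i,\qquad Q^\alpha_k\coloneqq\sum_i\ee_i\,p_i^\alpha\quad(1\le\alpha\le d),\qquad Q^{d+1}_k\coloneqq\sum_i\ee_i\,H_i,
\end{equation}
where $H_i\coloneqq\frac12|p_i|^2+\frac12U(q_i,q^i)$. Their Hamiltonian currents are the vector-valued observables $J^0_k\coloneqq\sum_i\ee_ip_i$ and
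\begin{equation}\label{eq:J}
\begin{aligned}
 J^\alpha_k&\coloneqq\sum_i\ee_i\Bigl(p_i^\alpha p_i-\frac12\sum_{j\ne i}\partial_\alpha V(q_{ij})\,q_{ij}\Bigr)\qquad(1\le\alpha\le d),\\
 J^{d+1}_k&\coloneqq\sum_i\ee_i\Bigl(H_ip_i-\frac14\sum_{j\ne i}\bigl((p_i+p_j)\cdot\nabla V(q_{ij})\bigr)\,q_{ij}\Bigr).
\end{aligned}
\end{equation}

Expanding the polynomials in \eqref{eq:obs} into centred factors splits $\Phi_k$ into three mutually orthogonal parts:
\begin{enumerate}[label=(\alph*)]
\item the \emph{positional part} $\Phi_k^\pos=c_0\sum_i\ee_i+\sum_{i\ne j}\ee_i\,\ell(q_{ij})$, with $\ell$ smooth and supported in the unit ball;
\item finitely many \emph{one-momentum terms} $\sum_i\theta_k(q_i,q^i)h(p_i)$, where $h$ is centred, $\theta_k$ is quasi-local and covariant, and $\theta_k-\ee\,\theta_0\prec|k|$;
\item finitely many \emph{two-momentum terms} $\sum_{i\ne j}\ee_i\,\ell_m(q_{ij})h(p_i)h'(p_j)$, with $h$ and $h'$ centred.
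\end{enumerate}

\begin{lem}\label{lem:static}
Let $\Phi$ be an observable, and let $v$ be the field given by Proposition~\ref{prop:BD} for $\Phi_0^\pos$. Then $\Var\Phi_k\le C|\Lambda|$, and
\begin{align}
 \bigl\|\Phi_k^\pos-\E\Phi_k^\pos-\delta(\ee v)\bigr\|&\le C|k||\Lambda|^{1/2},\label{eq:mod}\\
 \bigl|\Cov(\Phi_k,Q_k^\alpha)-\Cov(\Phi_0,Q_0^\alpha)\bigr|&\le C|k||\Lambda|.\label{eq:cov}
\end{align}
The covariance matrix of $Q_0^0,\dots,Q_0^{d+1}$ has its eigenvalues in $[c|\Lambda|,C|\Lambda|]$.
\end{lem}
\begin{proof}
Since $D_y\Phi^\pos_k\prec1$, the variance of (a) is bounded by Proposition~\ref{prop:BD}(i). The variances of (b) and (c) are bounded using the independence of the momenta. This argument needs only the exponential decay of the kernels.

For any field $b$ we have
\[
 D_y\delta(b)=b(y,q)+\sum_iD_yb(q_i,q^i)-z\int D_y(e^{-U}b)(x,q)\,dx .
\]
By \eqref{eq:v} and $|\ee(x)-\ee(y)|\le|k||x-y|$, this gives $D_y\delta(\ee v)-\ee(y)D_y\delta(v)\prec|k|$. Likewise,
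\begin{equation}\label{eq:Dmod}
 D_y\Phi_k^\pos-\ee(y)D_y\Phi_0^\pos\prec|k| .
\end{equation}
As $D_y\delta(v)=D_y\Phi_0^\pos$, Proposition~\ref{prop:BD}(i) yields \eqref{eq:mod}.

For the positional parts, \eqref{eq:cov} follows from \eqref{eq:mod}, the integration by parts \eqref{eq:GNZ}, and \eqref{eq:Dmod} applied to $Q^\alpha$. For the one-momentum terms it follows from $\theta_k-\ee\,\theta_0\prec|k|$. The fields $Q^\alpha$ have no two-momentum terms.

Finally, $\delta(e^U)\prec|\Lambda|^{1/2}$ by Lemma~\ref{lem:moments}, while $\Cov(\delta(e^U),N)=z|\Lambda|$ by \eqref{eq:GNZ}. Hence $\Var N\ge c|\Lambda|$. Conditioning on the positions gives $\Var(H-sN)\ge\frac d2\E N$ for all $s$. The total momentum is uncorrelated with $N$ and $H$, and its covariance matrix is $\E N$ times the identity. These facts prove the last claim.
\end{proof}

By Lemma~\ref{lem:static} there are unique coefficients $\Xi_\beta$, bounded uniformly in $L$, such that $\Phi_0-\sum_\beta\Xi_\beta Q_0^\beta$ is uncorrelated with every $Q_0^\alpha$. We define the \emph{projected observable}
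\[
 \hat\Phi_k\coloneqq\Phi_k-\E\Phi_k-\sum_\beta\Xi_\beta\,(Q_k^\beta-\E Q_k^\beta).
\]
For $k\ne0$ the means vanish by translation invariance.

We also record the local conservation laws. Symmetrise the pair terms of $AQ_k^\alpha$ in $i$ and $j$, and expand $\ee_i-\ee_j$ to first order. The remainder has mean zero and the form \eqref{eq:obs}, with kernels of size $O(|k|^2)$. Therefore
\begin{equation}\label{eq:cons}
 \|AQ_k^\alpha+\ii k\cdot J_k^\alpha\|\le C|k|^2|\Lambda|^{1/2},\qquad\|AQ_k^\alpha\|\le C|k||\Lambda|^{1/2}.
\end{equation}

\section{Functions controlled by the collisions}\label{sec:diss}

The Dirichlet form of $S$ is
\begin{equation}\label{eq:D}
 \cD(g)\coloneqq\E\sum_{i<j}\psi_{ij}\,|g-\Pi_{ij}g|^2 .
\end{equation}

\begin{defi}
A function $r$, depending on $L$ and $k$, is \emph{controlled} if
\[
 |\langle r,g\rangle|^2\le C|\Lambda|\,\bigl(\eps^2\|g\|^2+\cD(g)\bigr)\qquad\text{for all }g\in L^2(\mu).
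\]
\end{defi}

Clearly $r$ is controlled if $\|r\|^2\le C\eps^2|\Lambda|$, and in particular if $\|r\|\le C$. The purpose of this section is to find controlled functions of size $|\Lambda|^{1/2}$. For frozen positions the collisions define an electrical network with conductances $\psi_{ij}$, and we bound dual norms on this network by the energy of flows in $\Lambda$.

Let $K\coloneqq\nabla\Gamma$, where $\Delta\Gamma$ is the Dirac mass at $0$ minus $|\Lambda|^{-1}$. Thus $\Div(K*s)=s-\bar s$, where $\bar s$ is the average of $s$ over $\Lambda$. Scaling from the unit torus gives $|K(x)|\le C|x|^{1-d}$ and $|\nabla K(x)|\le C|x|^{-d}$. With a smooth cutoff we write $K=K_1+K_2$, where $K_1$ is supported in the unit ball and
\begin{equation}\label{eq:K}
 \int|K_1|\,dx\le C,\qquad|K_2(x)|\le C\jp x^{1-d},\qquad|\nabla K_2(x)|\le C\jp x^{-d}.
\end{equation}
The function $\jp x^{1-d}$ is bounded in $L^2(\Lambda)$ uniformly in $L$. This is where we need $d\ge3$.

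Fix a smooth probability density $\varphi$ supported in the unit ball. For a configuration $q$ and numbers $u=(u_j)$ and $\theta=(\theta_j)$ indexed by its particles, define
\[
 \cE_q(u)\coloneqq\eps^2\sum_j|u_j|^2+\sum_{j<l}\psi_{jl}|u_j-u_l|^2,\qquad
 |\theta|_q\coloneqq\sup_{\cE_q(u)\le1}\Bigl|\sum_j\theta_ju_j\Bigr| .
\]
The smoothed versions of $\theta$ are
\begin{equation}\label{eq:Theta}
 \Theta(y)\coloneqq\sum_j\theta_j\,\varphi(y-q_j),\qquad\Theta^*(y)\coloneqq\sum_j|\theta_j|\,\varphi(y-q_j).
\end{equation}

\begin{lem}\label{lem:flow}
There is a field $W\prec1$ such that, whenever $\Theta=\Div X+s$ in the sense of distributions,
\[
 |\theta|_q^2\le\int_\Lambda W(y,q)\,\bigl(|X|^2+(\Theta^*)^2+\eps^{-2}|s|^2\bigr)\,dy .
\]
\end{lem}
\begin{proof}
We may assume $q\ne\emptyset$. Extend $u$ to $\Lambda$ by giving each point the value at its nearest particle, and let $\tilde u$ be the convolution of this extension with $\varphi$. Put $r(y)\coloneqq2+\dist(y,q)$. Let $o(y)$ and $m(y)$ be the maxima of $|u_j-u_l|$ and of $|u_j|$ over the particles within distance $r(y)$ of $y$. Only these particles contribute to $\tilde u(y)$. Hence
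\[
 |\nabla\tilde u(y)|\le Co(y),\qquad|\tilde u(y)|\le m(y),\qquad|u_j-\tilde u(y)|\le o(y)\quad\text{if }|q_j-y|\le1 .
\]
It follows that
\[
 \Bigl|\sum_j\theta_ju_j\Bigr|\le\Bigl|\int\Theta\,\tilde u\Bigr|+\int\Theta^*o\le C\int\bigl((|X|+\Theta^*)\,o+|s|\,m\bigr).
\]
Set $W(y,q)\coloneqq(1+r(y))^{d+1}\bigl(1+\sup_{|x|\le2r(y)}\psi(x)^{-1}\bigr)$. Then $W\prec1$ by \eqref{eq:void} and $\nu<d$. Moreover,
\[
 \frac{o(y)^2+\eps^2m(y)^2}{W(y,q)}\le\sum_j\jp{y-q_j}^{-d-1}\Bigl(\eps^2|u_j|^2+\sum_{l>j}\psi_{jl}|u_j-u_l|^2\Bigr).
\]
The integral of the right-hand side is at most $C\cE_q(u)$. The Cauchy--Schwarz inequality gives the claim, after multiplying $W$ by a constant.
\end{proof}

We say that a field $\theta\prec1$ has \emph{normal fluctuations} if
\[
 Z-\E Z\prec\|w\|_2\qquad\text{for }Z=\sum_i\chi(q_i)\theta(q_i,q^i),
\]
whenever $|\chi|\le w$ and either $w=1$ or $w=\jp{\,\cdot-x_0}^{1-d}$ for some $x_0$. Quasi-local fields have this property by Lemma~\ref{lem:moments}.

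\begin{prop}\label{prop:controlled}
Let $h$ and $h'$ be centred polynomials.
\begin{enumerate}[label=(\roman*)]
\item For each $x$ and $q$, let $B(x,q)=(B_j(x,q))$ be indexed by the particles of $q$. Suppose that its smoothed versions \eqref{eq:Theta} satisfy $\Theta=\Div X+s_1+s_2$, with
\[
 \Theta^*(y)+|X(y)|\prec\jp{x-y}^{1-d},\qquad s_1(y)\prec\jp{x-y}^{-d},\qquad s_2(y)\prec\eps\jp{x-y}^{1-d}.
\]
Then $\sum_{i\ne j}B_j(q_i,q^i)h(p_i)h'(p_j)$ is controlled. The hypothesis holds in particular if $\Theta^*(y)\prec e^{-c|x-y|}$.
\item If $\theta\prec1$ and $h$ is orthogonal to $I^1,\dots,I^{d+1}$, then $\sum_i\theta(q_i,q^i)h(p_i)$ is controlled.
\item If $\theta$ is covariant and has normal fluctuations, then $\sum_i\bigl(\theta(q_i,q^i)-c_\theta\ee_i\bigr)h(p_i)$ is controlled for some bounded constant $c_\theta$.
\end{enumerate}
\end{prop}
\begin{proof}
Normalise $h$ and $h'$ to have variance one, and let $\E_p$ be the average over the momenta. Put $u_j\coloneqq\E_p[\bar g\,h(p_j)]$ and $u_{ij}\coloneqq\E_p[\bar g\,h(p_i)h'(p_j)]$ for $i\ne j$. Let $g^{jl}$ be $g$ with $p_j$ and $p_l$ exchanged. Since $\Pi_{jl}g$ is invariant under this exchange, Bessel's inequality gives
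\[
 \max\Bigl\{|u_j-u_l|^2,\ \sum_{i\ne j,l}|u_{ij}-u_{il}|^2\Bigr\}\le\E_p|g-g^{jl}|^2\le4\,\E_p|g-\Pi_{jl}g|^2 .
\]
It also gives $\sum|u_j|^2\le\E_p|g|^2$ and $\sum|u_{ij}|^2\le2\E_p|g|^2$. Hence $\E\,\cE_q(u)$ and $\E\sum_i\cE_{q^i}(u_{i\,\cdot})$ are both at most $4(\eps^2\|g\|^2+\cD(g))$. By the Cauchy--Schwarz inequality and \eqref{eq:GNZ}, we obtain two criteria:
\begin{itemize}
\item $\sum_j\theta_jh(p_j)$ is controlled if $\E|\theta|_q^2\le C|\Lambda|$;
\item the sum in (i) is controlled if $\E|B(x,q)|_q^2\le C$ for all $x$.
\end{itemize}

\emph{Ad} (i): Write $s_1=\Div(K*s_1)+\bar s_1$. The bound on $s_1$ gives
\[
 (K*s_1)(y)\prec\jp{x-y}^{1-d}\log(2+|x-y|),\qquad\bar s_1\prec L^{-d}\log L .
\]
The first bound is square-integrable uniformly in $L$, and $\eps^{-2}L^d(L^{-d}\log L)^2\le C$. Lemma~\ref{lem:flow}, with flow $X+K*s_1$ and source $\bar s_1+s_2$, now gives $\E|B(x,q)|_q^2\le C$.

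\emph{Ad} (ii): Consider the linearised collision operator
\[
 \tilde h\mapsto\E_p[\,T\mid p_1],\qquad T\coloneqq(1-\Pi_{12})\bigl(\tilde h(p_1)+\tilde h(p_2)\bigr).
\]
It is symmetric and maps polynomials to polynomials of no higher degree. Its quadratic form is $\frac12\E_p|T|^2$, so its kernel consists of the collision invariants, which are spanned by $1$ and the $I^\alpha$ \cite{CIP}. Hence $h$ is the image of a polynomial $\tilde h$. For this choice $T=h(p_1)+h(p_2)+P(p_1,p_2)$, where $P$ is a finite sum of products of two centred polynomials. Therefore
\[
 2h(p_1)=T'(p_1,p_2)-P(p_1,p_2),\qquad T'\coloneqq T+h(p_1)-h(p_2),\qquad\Pi_{12}T'=0 .
\]
The contribution of the event $N=1$ has bounded norm, by \eqref{eq:GNZ} and \eqref{eq:void}. When $N\ge2$, we apply the identity to each particle $i$ and its nearest neighbour $n(i)$. Each pair is used at most twice, so
\[
 \Bigl|\Bigl\langle\sum_i\theta(q_i,q^i)T'(p_i,p_{n(i)}),g\Bigr\rangle\Bigr|^2\le C\,\cD(g)\,\E\sum_i\frac{|\theta(q_i,q^i)|^2}{\psi_{i\,n(i)}}\le C|\Lambda|\cD(g),
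\]
again by \eqref{eq:GNZ} and \eqref{eq:void}. The terms coming from $P$ have the form (i), with $B_j(x,q)=\theta(x,q)$ if $q_j$ is the particle nearest to $x$ and $B_j=0$ otherwise. By \eqref{eq:void}, they satisfy $\Theta^*(y)\prec e^{-|x-y|}$.

\emph{Ad} (iii): By covariance, $\E[e^{-U}\theta(x,q)]=c_\theta\,\ee(x)\,\E e^{-U}$ for a bounded constant $c_\theta$. Replace $\theta$ by $\theta-c_\theta\ee$. This field still has normal fluctuations, and now $\E Z=0$ for every $\chi$. Write $\Theta=\Div X+s$ with
\[
 X(y)=\sum_i(K*\varphi)(y-q_i)\,\theta(q_i,q^i)\prec1,\qquad s=\frac1{|\Lambda|}\sum_i\theta(q_i,q^i)\prec|\Lambda|^{-1/2}.
\]
Since $\Theta^*\prec1$, Lemma~\ref{lem:flow} gives $\E|\theta|_q^2\le C(|\Lambda|+\eps^{-2})\le C|\Lambda|$.
\end{proof}

\section{Boltzmann--Gibbs inequality}\label{sec:BG}

The Boltzmann--Gibbs principle asserts that, in time averages, an observable may be replaced by its projection on the conserved fields. We prove that the error grows no faster than in the central limit theorem.

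\begin{theorem}\label{thm:BG}
Let $\Phi$ be an observable. For all $\omega\in\R$ and $0<t\le(\eps^2+\omega^2)^{-1}$,
\[
 \E\Bigl|\int_0^te^{\ii\omega s}\,\hat\Phi_k(s)\,ds\Bigr|^2\le\frac C\gamma\,t\,|\Lambda| .
\]
\end{theorem}

The theorem rests on the following decomposition.

\begin{prop}\label{prop:FD}
For every observable $\Phi$ there is a function $f$ in the domain of $A$ such that $\|f\|^2+\cD(f)\le C|\Lambda|$ and $\hat\Phi_k-Af$ is controlled.
\end{prop}

Let us explain the idea before giving the proof. If $f=\sum_ip_i\cdot(e^UG)(q_i,q^i)$ for a vector field $G$, then the average of $Af$ over the momenta is $\sum_i(e^U\Div G)(q_i,q^i)$. The positional part of $\hat\Phi_0$ equals $\delta(v)$, so we should solve $\Div G=e^{-U}v$. The right-hand side has mean zero because we have projected out the particle number. In $d\ge3$, a quasi-local source of mean zero generates a field $G$ with bounded moments. The rest of $Af$ is quadratic in the momenta, with coefficients that decay only like $\jp x^{1-d}$. Two cancellations compensate for this slow decay: the mean force on a particle vanishes (Step~3 below), and the source is covariant (Step~4).

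\begin{proof}[Proof of Proposition~\ref{prop:FD}]
Put $T^\alpha\coloneqq\sum_i\ee_iI^\alpha(p_i)$. We write $r\equiv r'$ if $r-r'$ is the sum of a controlled function and a linear combination of $T^1,\dots,T^{d+1}$. Every centred polynomial is a combination of the $I^\alpha$ and of a polynomial orthogonal to them. Hence Proposition~\ref{prop:controlled}(ii) and (iii) give
\begin{equation}\label{eq:one}
 \sum_i\theta(q_i,q^i)h(p_i)\equiv0\quad\text{if $h$ is centred and $\theta$ is covariant with normal fluctuations.}
\end{equation}
Let $v$ be the field given by Proposition~\ref{prop:BD} for the positional part of $\hat\Phi_0$. By \eqref{eq:one}, Proposition~\ref{prop:controlled}(i) and \eqref{eq:mod},
\begin{equation}\label{eq:reduce}
 \hat\Phi_k\equiv\delta(\ee v).
\end{equation}

\emph{Step 1: construction of $f$.} Define the covariant fields
\[
 a\coloneqq\ee\,e^{-U}v,\qquad G(\cdot,q)\coloneqq K*a(\cdot,q),\qquad F\coloneqq e^UG,
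\]
and let $f\coloneqq\sum_ip_i\cdot F(q_i,q^i)$. By \eqref{eq:GNZ},
\[
 z|\Lambda|\,\E[e^{-U}v]=\Cov(\hat\Phi_0,N)=0,
\]
so $\E a(x,q)=0$. The field $a$ inherits the bounds \eqref{eq:v}. Differentiating the covariance relation gives
\begin{equation}\label{eq:transl}
 \nabla_xa(x,q)+\sum_j\nabla_{q_j}a(x,q)=-\ii k\,a(x,q),
\end{equation}
and in particular $\nabla_xa\prec1$. For fixed $N$ these fields are Lipschitz, and derivatives are understood almost everywhere.

We have $G=K_1*a+K_2*a$ and $\nabla_xG=K_1*\nabla_xa+\nabla K_2*a$. We estimate the terms with $K_1$ directly, and those with $K_2$ and the spatial average $\bar a$ by Lemma~\ref{lem:moments}. This gives
\begin{equation}\label{eq:G}
 G,\ D_yG,\ F,\ \nabla_xF\prec1,\qquad\bar a\prec|\Lambda|^{-1/2},\qquad D_y\bar a\prec|\Lambda|^{-1}.
\end{equation}
With $F_i\coloneqq F(q_i,q^i)$, it follows that
\[
 \|f\|^2=\E\sum_i|F_i|^2\le C|\Lambda|,\qquad\cD(f)=\frac12\,\E\sum_{i<j}\psi_{ij}|F_i-F_j|^2\le C|\Lambda| .
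\]
For fixed $L$ and $N$, the function $f$ is linear in the momenta and Lipschitz in the positions, with constants growing at most exponentially in $N$. By mollification in the positions, it belongs to the domain of $A$.

\emph{Step 2: the terms of $Af$.} Since $\Div F-\nabla_xU\cdot F=e^U(a-\bar a)=\ee v-e^U\bar a$, we have $Af=\delta(\ee v)+r_0+r_1+r_2+r_3$, where
\begin{align*}
 r_0&\coloneqq z|\Lambda|\,\bar a(q)-\sum_ie^{U(q_i,q^i)}\bar a(q^i),&
 r_1&\coloneqq\sum_i\nabla_xF(q_i,q^i):\Bigl(p_i\otimes p_i-\frac{|p_i|^2}d\mathrm{Id}\Bigr),\\
 r_2&\coloneqq\sum_i\Div F(q_i,q^i)\Bigl(\frac{|p_i|^2}d-1\Bigr),&
 r_3&\coloneqq\sum_{i\ne j}p_i\cdot(p_j\cdot\nabla_{q_j})F(q_i,q^i).
\end{align*}
By \eqref{eq:G} and $\delta(e^U)\prec|\Lambda|^{1/2}$,
\[
 r_0=-\bar a(q)\,\delta(e^U)+\sum_ie^{U(q_i,q^i)}D_{q_i}\bar a(q^i)\prec1 .
\]
Thus $r_0$ is controlled. The term $r_1$ is controlled by Proposition~\ref{prop:controlled}(ii).

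\emph{Step 3: the term $r_2$.} We have $\Div F=\ee v-e^U\bar a+b\cdot G$, where $b\coloneqq\nabla_xe^U$ is quasi-local. The field $\ee v$ is covered by \eqref{eq:one}. The contribution of $e^U\bar a$ has bounded norm, by \eqref{eq:G} and the independence of the momenta. To conclude that $r_2\equiv0$, we show that $\theta\coloneqq b\cdot G$ has normal fluctuations.

Let $w$, $\chi$ and $Z$ be as in the definition of this property. Then
\[
 D_yZ=\chi(y)\theta(y,q)+\sum_i\chi(q_i)\bigl[D_yb\cdot(G+D_yG)+b\cdot D_yG\bigr](q_i,q^i).
\]
The first term and the terms containing $D_yb$ sum to a quantity $\prec w(y)$. In the remaining terms we use
\begin{align*}
 D_yG(x,q)={}&\int K_2(x-y')D_ya(y',q+x)\,dy'\\
 &+\int K_1(x-y')D_ya(y',q)\,dy'-\int K_2(x-y')D_xD_ya(y',q)\,dy' .
\end{align*}
By \eqref{eq:v}, $D_xD_ya(y',q)\prec\min\{e^{-\eta|x-y'|},e^{-\eta|y-y'|}\}$. Hence the second line is $\prec e^{-c|x-y|}$, and its contribution to $D_yZ$ is again $\prec w(y)$. As $q^i+q_i=q$, the first line contributes
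\[
 \int D_ya(y',q)\,Z'(y')\,dy',\qquad Z'(y')\coloneqq\sum_i\chi(q_i)K_2(q_i-y')\cdot b(q_i,q^i).
\]
Now $\E[e^{-U}b]=\E\nabla_xU=0$, so $\E Z'(y')=0$ by \eqref{eq:GNZ}. Lemma~\ref{lem:moments} therefore gives
\[
 Z'(y')\prec w_1(y')\coloneqq\Bigl(\int w(x)^2\jp{x-y'}^{2-2d}\,dx\Bigr)^{1/2},\qquad\|w_1\|_2+\|w_1\|_\infty\le C\|w\|_2 .
\]
Altogether $D_yZ\prec w(y)+(e^{-\eta|\cdot|}*w_1)(y)$. A second application of Lemma~\ref{lem:moments} gives $Z-\E Z\prec\|w\|_2$, as required.

\emph{Step 4: the term $r_3$.} We verify the hypothesis of Proposition~\ref{prop:controlled}(i). Fix a component of $F$, and take the same component of $G$ and $K$. Fix also a coordinate direction $\beta$, and write $\partial_{q_j}$, $\partial_y$ and $\partial$ for derivatives in that direction. The coefficients to be considered are
\[
 B_j(x,q)=\bigl(\partial_{q_j}e^{U(x,q)}\bigr)G(x,q)+e^{U(x,q)}\int K(x-y')\,\partial_{q_j}a(y',q)\,dy' .
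\]
By \eqref{eq:v}, $\Theta^*(y)\prec\jp{x-y}^{1-d}$. The first term and the part involving $K_1$ contribute $\prec e^{-c|x-y|}$ to $\Theta(y)$, and we put them in $s_1$. Apart from the factor $e^{U(x,q)}\prec1$, which does not depend on $y$, there remains
\[
 \Theta_2(y)\coloneqq\int K_2(x-y')\sum_j\varphi(y-q_j)\,\partial_{q_j}a(y',q)\,dy' .
\]
Moving each $q_j$ to $y'$ along a shortest segment, we get
\[
 \sum_j\varphi(y-q_j)\,\partial_{q_j}a(y',q)=\varphi(y-y')\sum_j\partial_{q_j}a(y',q)+\Div_yY(y,y'),
\]
\[
 Y(y,y')\coloneqq-\sum_j\partial_{q_j}a(y',q)\,(q_j-y')\int_0^1\varphi\bigl(y-y'-\tau(q_j-y')\bigr)\,d\tau .
\]
Only particles with $|q_j-y'|\ge|y-y'|-1$ contribute to $Y$, so $Y(y,y')\prec e^{-c|y-y'|}$. We now insert \eqref{eq:transl} and integrate by parts in $y'$:
\begin{align*}
 \Theta_2(y)={}&\Div_y\int K_2(x-y')Y(y,y')\,dy'-\partial_y\int K_2(x-y')\varphi(y-y')a(y',q)\,dy'\\
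 &-\int(\partial K_2)(x-y')\varphi(y-y')a(y',q)\,dy'-\ii k_\beta\int K_2(x-y')\varphi(y-y')a(y',q)\,dy' .
\end{align*}
By \eqref{eq:K}, the first line is the divergence of a flow $\prec\jp{x-y}^{1-d}$. The two terms in the second line are $\prec\jp{x-y}^{-d}$ and $\prec|k|\jp{x-y}^{1-d}$, respectively. Thus $r_3$ is controlled.

\emph{Step 5: the conserved directions.} Combining \eqref{eq:reduce} with Steps 2--4, we find
\[
 \hat\Phi_k=Af+r+\sum_{\alpha=1}^{d+1}c_\alpha T^\alpha\qquad\text{with $r$ controlled.}
\]
Take the inner product with $Q\coloneqq Q_k^\beta-\E Q_k^\beta$, where $1\le\beta\le d+1$. Each of $\langle\hat\Phi_k,Q\rangle$, $\langle Af,Q\rangle=-\langle f,AQ\rangle$ and $\langle r,Q\rangle$ is $O(\eps|\Lambda|)$. This follows from \eqref{eq:cov}, from \eqref{eq:cons}, and from
\[
 \cD(Q)\le C\,\E\sum_{i<j}\psi_{ij}|\ee_i-\ee_j|^2\le C|k|^2|\Lambda|,
\]
respectively. The matrix $\langle T^\alpha,Q_k^\beta\rangle$ equals $\E N\operatorname{diag}(1,\dots,1,d/2)$. Hence $|c_\alpha|\le C\eps$, and $\sum c_\alpha T^\alpha$ is itself controlled.
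\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BG}]
Put $u\coloneqq\hat\Phi_k$ and $\lambda\coloneqq1/t$. For $t\le1$ the claim follows from $\|u\|^2\le C|\Lambda|$, so we assume $\eps^2+\omega^2\le\lambda\le1$. Let $g\coloneqq(\lambda-\ii\omega-A-\gamma S)^{-1}u$. For fixed $N$ the operator $S$ is bounded, so the generator and $A$ have the same domain. The identities below are obtained for each $N$ and then summed. First,
\[
 n^2\coloneqq\lambda\|g\|^2+\gamma\cD(g)=\operatorname{Re}\langle g,u\rangle .
\]
Write $u=Af+r$ as in Proposition~\ref{prop:FD}. Then $|\langle g,r\rangle|\le C\gamma^{-1/2}|\Lambda|^{1/2}n$. Since $|\lambda-\ii\omega|^2\le2\lambda$, we also have
\[
 |\langle g,Af\rangle|=\bigl|\langle u-(\lambda-\ii\omega)g+\gamma Sg,f\rangle\bigr|\le C|\Lambda|+C|\Lambda|^{1/2}n .
\]
Together these bounds give $n^2\le C|\Lambda|/\gamma$.

Let $\mathsf m$ be the spectral measure of the stationary process $u(s)$, so that $\langle u(s),u(0)\rangle=\int e^{\ii s\tau}\mathsf m(d\tau)$. Then $n^2=\int\lambda(\lambda^2+(\tau+\omega)^2)^{-1}\mathsf m(d\tau)$, and
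\[
 \E\Bigl|\int_0^te^{\ii\omega s}u(s)\,ds\Bigr|^2\le\int\min\Bigl\{\frac1{\lambda^2},\frac4{(\tau+\omega)^2}\Bigr\}\,\mathsf m(d\tau)\le5\,t\,n^2 .\qedhere
\]
\end{proof}

\section{Transport coefficients and hydrodynamic modes}\label{sec:transport}

We now derive the two main results. Both follow from one two-sided estimate for the time-integrated currents.

\subsection{Green--Kubo coefficients}

Momentum and energy are transported both by the Hamiltonian motion and by the collisions. For $1\le\alpha\le d+1$, the projected integrated current is the vector
\begin{equation}\label{eq:Jint}
 \cJ^\alpha_{k,\omega}(t)\coloneqq\int_0^te^{\ii\omega s}\hat J^\alpha_k(s)\,ds+\sum_{\text{collisions}}e^{\ii\omega s}\,\ee_{ij}\,q_{ij}\,\Delta I^\alpha_i .
\end{equation}
The sum runs over the collisions at times $s\le t$. In it, $\{i,j\}$ is the colliding pair and $\Delta I_i=-\Delta I_j$ is the jump of $I(p_i)$. For $\xi=(\xi_1,\dots,\xi_{d+1})\in(\mathbb C^d)^{d+1}$, put
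\[
 \xi\cdot\cJ_{k,\omega}\coloneqq\sum_\alpha\xi_\alpha\cdot\cJ_{k,\omega}^\alpha,\qquad
 \kappa_L(\xi,t)\coloneqq\frac{\E|\xi\cdot\cJ_{0,0}(t)|^2}{2t|\Lambda|}.
\]
An off-diagonal component of the momentum current gives the shear viscosity. Its trace, divided by $d$, gives the bulk viscosity. A component of the energy current gives the heat conductivity (cf.\ \cite{Helfand,Spohn,BBO}).

\begin{theorem}[Finite transport coefficients]\label{thm:GK}
Assume $d\ge3$, \ref{A1} and \ref{A2}. There are $c,C,L_0>0$ such that
\[
 c\,\gamma\,|\xi|^2\le\kappa_L(\xi,t)\le C\gamma^{-1}|\xi|^2
\]
for all $\xi$, all $0<\gamma\le1$, all $L\ge L_0$ and all $0<t\le L^2$.
\end{theorem}

This is the case $k=0$, $\omega=0$ of the next proposition. For the lower bound we test the current against a divergence-free flow on the collision network, in the spirit of Thomson's principle. Cross terms are handled by time reversal, as in \cite{BBO}.

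\begin{prop}\label{prop:current}
Let $|\xi|=1$ and $0<t\le(\eps^2+\omega^2)^{-1}$. Then $\|\xi\cdot\cJ_{k,\omega}(t)\|^2\le C\gamma^{-1}t|\Lambda|$. If in addition $|k|\le c$ and $|k|^2t\le c\gamma$, then $\|\xi\cdot\cJ_{k,\omega}(t)\|^2\ge c\gamma t|\Lambda|$.
\end{prop}
\begin{proof}
\emph{Step 1: upper bound.} The mean of $\Delta I_i$ over the outcomes of a collision is $(I(p_j)-I(p_i))/2$. Therefore
\[
 \xi\cdot\cJ_{k,\omega}(t)=\int_0^te^{\ii\omega s}u(s)\,ds+\mathcal M(t),\qquad u\coloneqq\sum_\alpha\xi_\alpha\cdot\bigl(\hat J_k^\alpha+\gamma\tilde J_k^\alpha\bigr),
\]
where $\mathcal M$ is the compensated sum of jumps and
\[
 \tilde J_k^\alpha\coloneqq\frac14\sum_{i\ne j}\ee_i\,\psi_{ij}\,q_{ij}\bigl(I^\alpha(p_j)-I^\alpha(p_i)\bigr).
\]
The observable $\tilde J^\alpha$ equals its projected version. Indeed, $\tilde J_0^\alpha=-\frac12\sum_iI^\alpha(p_i)\sum_{j\ne i}\psi_{ij}q_{ij}$ has mean zero over the momenta, and $\sum_{i\ne j}\psi_{ij}q_{ij}=0$. Thus Theorem~\ref{thm:BG} applies to $u$. Since
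\[
 \|\mathcal M(t)\|^2\le C\gamma t\,\E\sum_{i<j}\psi_{ij}|q_{ij}|^2\le C\gamma t|\Lambda|,
\]
the upper bound follows.

\emph{Step 2: a divergence-free flow.} Consider the Voronoi tessellation of the periodic extension of $q$. Let $R_i$ be the largest distance from $q_i$ to a point of its cell. If $R_i>r$, then $q_i$ lies on the boundary of an empty ball of radius $r$. That ball contains one of a bounded number of balls of radius $r/2$ determined by $q_i$ and $r$. By \eqref{eq:GNZ} and \eqref{eq:void},
\begin{equation}\label{eq:Rtail}
 \E\,\#\{i:R_i>r\}\le C|\Lambda|e^{-cr^d}.
\end{equation}
In particular, the event $\Omega\coloneqq\{q\ne\emptyset,\ \max_iR_i<L/4\}$ has probability at least $1/2$ for large $L$.

On $\Omega$, let $\sigma_{ij}$ be $q_{ij}/|q_{ij}|$ times the area of the common face of the cells of $i$ and $j$. Off $\Omega$, let $\sigma_{ij}=0$. Then $\sigma_{ij}=0$ unless $|q_{ij}|\le2R_i$, and $\sum_j|\sigma_{ij}|\le CR_i^{d-1}$ by convexity of the cells. Applying the divergence theorem in each cell, to $1$ and to $x-q_i$, gives
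\begin{equation}\label{eq:vor}
 \sum_{j\ne i}\sigma_{ij}=0,\qquad\sum_{i<j}q_{ij}\otimes\sigma_{ij}=|\Lambda|\,\mathbf 1_\Omega\,\mathrm{Id}.
\end{equation}
Define
\[
 \mathcal Y(t)\coloneqq\sum_{\text{collisions}}e^{\ii\omega s}\,\ee_{ij}\sum_\alpha\frac{\xi_\alpha\cdot\sigma_{ij}}{\psi_{ij}}\,\Delta I_i^\alpha=\int_0^te^{\ii\omega s}u'(s)\,ds+\mathcal M'(t),
\]
where $\mathcal M'$ is the compensated sum. By the first identity in \eqref{eq:vor},
\[
 u'=-\frac\gamma4\sum_{\alpha,i}I^\alpha(p_i)\sum_{j\ne i}(\ee_j-\ee_i)\,\xi_\alpha\cdot\sigma_{ij}.
\]
Using \eqref{eq:Rtail} and \ref{A2}, we obtain
\begin{equation}\label{eq:Ybounds}
 \|u'\|\le C\gamma|k||\Lambda|^{1/2},\qquad\|\mathcal M'(t)\|^2\le C\gamma t|\Lambda| .
\end{equation}
Hence $\|\mathcal Y(t)\|^2\le C\gamma t|\Lambda|$ when $|k|^2t\le1$.

\emph{Step 3: lower bound.} Let $\Sigma$ be the matrix of second moments of $\Delta I_i$ in a collision of two independent Gaussian momenta. It is positive definite, because $\Delta I_i=(\Delta p_i,\frac12(p_i+p_j)\cdot\Delta p_i)$, where $\Delta p_i$ is isotropic and independent of $p_i+p_j$. We have $1-|\ee_{ij}|^2\le|k|^2|q_{ij}|^2$. The second identity in \eqref{eq:vor} therefore gives
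\[
 \operatorname{Re}\langle\mathcal M(t),\mathcal M'(t)\rangle=\gamma t\,\E\sum_{i<j}|\ee_{ij}|^2\sum_{\alpha,\beta}\Sigma^{\alpha\beta}(\xi_\alpha\cdot q_{ij})\,\overline{(\xi_\beta\cdot\sigma_{ij})}\ge(c-C|k|^2)\,\gamma t|\Lambda| .
\]
The time-reversed process has the same collision mechanism, and reversal changes the sign of each $\Delta I_i$. Fix $s\le t$. We use the forward martingale for the collisions after $s$, and the backward martingale for those before $s$. This gives
\[
 \langle u(s),\mathcal Y(t)\rangle=\Bigl\langle u(s),\int_0^t\operatorname{sgn}(s'-s)\,e^{\ii\omega s'}u'(s')\,ds'\Bigr\rangle .
\]
Multiply by $e^{\ii\omega s}$ and integrate first in $s$, over $[0,s']$ and over $[s',t]$. By Theorem~\ref{thm:BG} and \eqref{eq:Ybounds},
\[
 \Bigl|\Bigl\langle\int_0^te^{\ii\omega s}u(s)\,ds,\mathcal Y(t)\Bigr\rangle\Bigr|\le C|k|(t/\gamma)^{1/2}\,\gamma t|\Lambda| .
\]
The inner product of $\mathcal M(t)$ with $\int_0^te^{\ii\omega s}u'\,ds$ obeys the same bound, by the Cauchy--Schwarz inequality. If $|k|$ and $|k|^2t/\gamma$ are small, we conclude that $|\langle\xi\cdot\cJ_{k,\omega}(t),\mathcal Y(t)\rangle|\ge c\gamma t|\Lambda|$. Dividing by $\|\mathcal Y(t)\|$ proves the lower bound.
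\end{proof}

\subsection{The Navier--Stokes time scale}

Let $k\ne0$ be small, and let $\cP_k$ be the orthogonal projection on the span of $Q_k^0,\dots,Q_k^{d+1}$. By Lemma~\ref{lem:static}, the Gram matrix of these functions is comparable to $|\Lambda|\,\mathrm{Id}$. The restriction of $\cP_kA$ to their span is skew-adjoint. A \emph{hydrodynamic mode} is one of its normalised eigenvectors:
\[
 \cP_kA\zeta=-\ii\omega\zeta,\qquad\|\zeta\|=1,\qquad\omega\in\R .
\]
By \eqref{eq:cons}, $|\omega|\le C|k|$.

\begin{rem}
Write $J^\alpha_k=\hat J_k^\alpha+\sum_\beta\Xi^\alpha_\beta Q_k^\beta$. The coefficients $\Xi^\alpha_\beta$ are the derivatives of the mean currents with respect to the mean conserved quantities, within the family of Gibbs measures on $\Lambda$. By \eqref{eq:cov} and \eqref{eq:cons}, the matrix of $\cP_kA$ is $-\ii k\cdot\Xi+O(|k|^2)$. Its leading term is the symbol of the linearised Euler equations, whose eigenvectors are the two sound modes, the $d-1$ shear modes and the heat mode.
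\end{rem}

\begin{theorem}[Damping of the modes]\label{thm:modes}
Assume $d\ge3$, \ref{A1} and \ref{A2}. There are $c,C>0$ such that, for $0<\gamma\le1$ and $0<|k|\le c$, every hydrodynamic mode satisfies
\[
 \E\bigl|\zeta(t)-e^{-\ii\omega t}\zeta(0)\bigr|^2\le C\gamma^{-1}|k|^2t\qquad\text{for all }t>0,
\]
and
\[
 \E\bigl|\zeta(t)-e^{-\ii\omega t}\zeta(0)\bigr|^2\ge c\,\gamma|k|^2t\qquad\text{for }0<t\le c\gamma|k|^{-2}.
\]
\end{theorem}
\begin{proof}
The upper bound is trivial for $t>c\gamma|k|^{-2}$, so let $t\le c\gamma|k|^{-2}$. Since $|k|\ge2\pi/L$ and $|\omega|\le C|k|$, Proposition~\ref{prop:current} applies if $c$ is small.

Write $\zeta=|\Lambda|^{-1/2}\sum_\alpha c_\alpha Q_k^\alpha$, and set $\xi_\alpha\coloneqq c_\alpha k/|k|$ for $\alpha\ge1$. We claim that $|\xi|$ is bounded above and below. The norm of $(c_0,\dots,c_{d+1})$ is comparable to one, so it suffices to show $|c_0|\le C|\xi|$. Test the eigenvalue equation against $P\coloneqq k\cdot J_k^0/|k|$, which lies in the range of $\cP_k$. We have $AQ_k^0=-\ii|k|P$, $\langle Q_k^0,P\rangle=0$ and $\|P\|^2=\E N$. With \eqref{eq:cons}, this gives $|c_0||k|\,\E N\le C|k||\xi||\Lambda|$, which proves the claim.

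Next, \eqref{eq:cov} gives $\|\cP_k\hat J_k^\alpha\|\le C|k||\Lambda|^{1/2}$, and $\hat J^0_k=0$. Applying $1-\cP_k$ to \eqref{eq:cons}, we find
\[
 \Bigl\|A\zeta+\ii\omega\zeta+\ii|k||\Lambda|^{-1/2}\sum_{\alpha\ge1}\xi_\alpha\cdot\hat J_k^\alpha\Bigr\|\le C|k|^2 .
\]
In a collision $Q_k^0$ does not change. For $\alpha\ge1$, the field $Q_k^\alpha$ jumps by $(\ee_i-\ee_j)\Delta I_i^\alpha$, and
\[
 \ee_i-\ee_j=-\ii\,k\cdot q_{ij}\,\ee_{ij}+O(|k|^2|q_{ij}|^2).
\]
The jumps due to the error term have a martingale part of norm at most $C|k|^2(\gamma t|\Lambda|)^{1/2}$. Their drift has mean zero and the form \eqref{eq:obs}, with kernels bounded by $C|k|^2e^{-c|x|}$. Its norm is therefore at most $C|k|^2|\Lambda|^{1/2}$. Summing up,
\[
 \Bigl\|e^{\ii\omega t}\zeta(t)-\zeta(0)+\ii|k||\Lambda|^{-1/2}\,\xi\cdot\cJ_{k,\omega}(t)\Bigr\|\le C|k|^2\bigl(t+\sqrt{\gamma t}\bigr).
\]
When $|k|$ and $|k|^2t/\gamma$ are small, the right-hand side is a small multiple of $|k|\sqrt{\gamma t}$. Both bounds now follow from Proposition~\ref{prop:current}.
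\end{proof}

\begin{rem}
On the Euler time scale $t\sim|k|^{-1}$, the upper bound tends to zero as soon as $\gamma\gg|k|$. The linearised Euler equations thus also hold for a noise whose strength vanishes in the limit, in the spirit of \cite{OVY}.
\end{rem}

\section{Discussion}

We have shown that an interacting Hamiltonian fluid with a conservative noise on the momenta has normal transport in $d\ge3$. Its Green--Kubo coefficients are of order one, and its hydrodynamic modes lose coherence on the time scale $|k|^{-2}$. No low-density or weak-coupling limit is taken, and the kinetic energy is the physical one.

Our estimates do not show that $\kappa_L(\xi,t)$ converges as $L\to\infty$ and $t\to\infty$. That convergence would be needed to obtain the linearised Navier--Stokes equations with definite coefficients. The lattice-gas proofs \cite{EMY,LY} use a grading of the generator by polynomial degree together with a non-degenerate symmetric part, and neither is available here.

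The assumptions enter at specific places. The positivity of $\psi$ keeps the collision network connected in Lemma~\ref{lem:flow}. For a noise of finite range, as in \cite{LO}, isolated particles would have to be treated through their free motion. The boundedness of $V$ gives moments of the factor $e^U$ in $f$. For hard cores, the field $G$ would have to avoid the excluded regions. Finally, $\jp x^{1-d}$ is not square-integrable when $d=2$, which is consistent with the divergence predicted in that dimension \cite{AW,EHL}.

\appendix

\section{Birth-and-death representation}\label{sec:BD}

We prove Proposition~\ref{prop:BD} with the help of an auxiliary birth-and-death process. Part (i) is known in $\R^d$ \cite{BCC,KL}, and a short proof on the torus comes with the argument. Representations of the form $\delta(v)$ underlie Stein's method and the Helffer--Sj\"ostrand identity for Gibbs point processes \cite{SS,Jun}. We need in addition the pointwise decay of $v$ and its regularity in the particle positions.

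Consider the generator
\[
 \cG F(q)\coloneqq\sum_i\bigl(F(q^i)-F(q)\bigr)+z\int e^{-U(y,q)}D_yF(q)\,dy=-\delta(DF),
\]
where $DF$ is the field $(x,q)\mapsto D_xF(q)$. By \eqref{eq:GNZ}, it is reversible with respect to the law of the positions. Let $\cG^y$ be the same generator with the birth rate $ze^{-U(\cdot,q+y)}$. In both processes the configuration is contained in the union of the initial one and a Poisson process of intensity $z$. In particular, the resolvents $(1-\cG)^{-1}$, $(2-\cG)^{-1}$ and $(2-\cG^y)^{-1}$ are two-sided inverses on functions of polynomial growth in $N$. Put $R\coloneqq(1-\cG)^{-1}$.

A direct computation gives $D_x\cG F=(\cG-1)D_xF-(\cT DF)(x,\cdot)$, where
\[
 \cT v(x,q)\coloneqq z\int\bigl(1-e^{-V(x-x')}\bigr)e^{-U(x',q)}\,v(x',q+x)\,dx' .
\]
This yields the first of the following two identities. The second comes from evaluating $(1-\cG)RF=F$ at $q+y$:
\begin{align}
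 (2-\cG)D_yRF&=D_yF-(\cT DRF)(y,\cdot),\label{eq:res1}\\
 (2-\cG^y)\bigl[RF(\cdot+y)\bigr]&=F(\cdot+y)+RF.\label{eq:res2}
\end{align}
Put $\alpha\coloneqq zC_V<1$. Fix $\vartheta>1$ so close to $1$ that $\alpha\vartheta^3<1$ and $\rho\coloneqq\vartheta/(2-\alpha\vartheta^2)<1$.

\begin{proof}[Proof of Proposition~\ref{prop:BD}]
\emph{Step 1: the Poincar\'e inequality and the field $v$.} Let $\|v\|_*\coloneqq\sup_{x,q}|v(x,q)|/(M_L+N)^2$. If $M_L$ is large enough, depending on $L$, then in this norm $(n-\cG)^{-1}$ is bounded by $\vartheta/n$ for $n=1,2$, and $\cT$ is bounded by $\alpha\vartheta$. By \eqref{eq:res1}, $\|DRF\|_*\le\rho\|DF\|_*$ for every $F$ of at most quadratic growth. Iterating, and adding particles one at a time, we get
\[
 |R^nF(q)-\E F|\le C_{F,L}\,\rho^n(1+N)^3 .
\]
The operator $R$ is self-adjoint and bounded functions are dense. By the spectral theorem, $R$ therefore has norm at most $\rho$ on functions of mean zero. So $-\cG$ has a spectral gap of at least $\rho^{-1}-1$, independently of $L$. This proves (i) for bounded $F$, and truncation gives the general case.

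The series $\Psi\coloneqq\sum_{n\ge1}R^n(\Phi-\E\Phi)$ converges and solves $-\cG\Psi=\Phi-\E\Phi$. Thus $v\coloneqq D\Psi$ is translation invariant, $\delta(v)=\Phi-\E\Phi$, and $\|v\|_*<\infty$. Moreover $(1-\cG)v+\cT v=D\Phi$. Since $R\cT$ is a contraction for $\|\cdot\|_*$,
\begin{equation}\label{eq:Neumann}
 v=\sum_{n\ge0}(-R\cT)^nR\,D\Phi .
\end{equation}

\emph{Step 2: bounds uniform in $L$.} Choose $\eta$ with $e^\eta<\vartheta$. Then choose $M$, independent of $L$, such that
\[
 \varpi_{x'}(q+y)\le\vartheta\varpi_x(q)\quad\text{for }|x-x'|\le1,\qquad z\int_{\R^d}e^{-\eta|y|}\,dy\le(\vartheta-1)M .
\]
By the Poisson domination above, the semigroups of $\cG$ and $\cG^y$ map $\varpi_x$ to at most $\vartheta\varpi_x$. For fixed $x$, define
\[
 |F|_0\coloneqq\sup_q\frac{|F(q)|}{\varpi_x(q)},\qquad
 |F|_1\coloneqq\sup_ye^{\eta|x-y|}|D_yF|_0,\qquad
 |F|_2\coloneqq\sup_{0<|y-y'|\le1}e^{\eta|x-y|}\frac{|D_yF-D_{y'}F|_0}{|y-y'|}.
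\]
For a field $v$, let $[v]_m$ be the supremum over $x$ of $|v(x,\cdot)|_m$, with the seminorm based at $x$.

Suppose that the three seminorms of $F$ are finite. Clearly $|RF|_0\le\vartheta|F|_0$. Since $\Lambda$ is bounded, this also shows that $|RF|_1$ is finite. By \eqref{eq:res1},
\[
 |RF|_1\le\frac\vartheta2\bigl(|F|_1+\alpha\vartheta^2|RF|_1\bigr),\qquad\text{so}\qquad|RF|_1\le\vartheta|F|_1 .
\]
Subtracting two instances of \eqref{eq:res2} gives
\[
 (2-\cG^{y'})(D_{y'}RF-D_yRF)=D_{y'}F-D_yF+(\cG^{y'}-\cG^y)\bigl[RF(\cdot+y)\bigr].
\]
The two birth rates differ by at most $C|y-y'|$, and only within distance $2$ of $y$. The last term is therefore at most $C|y-y'|e^{-\eta|x-y|}|RF|_1\varpi_x$. Hence $|RF|_2\le\vartheta|F|_2+C|F|_1$.

We turn to $\cT$. For $|x-x'|\le1$, the function $y\mapsto e^{-U(x',q+y)}$ is bounded by $1$ and uniformly Lipschitz, and it equals $e^{-U(x',q)}$ when $|x-y|>2$. The product rule then gives
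\[
 [\cT v]_0\le\alpha\vartheta[v]_0,\qquad[\cT v]_m\le\alpha\vartheta^2[v]_m+C[v]_0\quad(m=1,2).
\]
Thus the action of $R\cT$ on $([v]_0,[v]_1,[v]_2)$ is dominated by a triangular matrix, independent of $L$, whose diagonal entries are at most $\alpha\vartheta^3<1$. The field
\[
 D_x\Phi=c_0+\sum_j\bigl(\ell(x-q_j)+\ell(q_j-x)\bigr)
\]
has all three seminorms bounded uniformly in $L$. By \eqref{eq:Neumann}, so does $v$. This is \eqref{eq:v}.
\end{proof}

\end{document}
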